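\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Hydrodynamic limit of mixing lattice gases without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
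\maketitle

\section*{Abstract}
We prove the diffusive hydrodynamic limit for every finite range, locally irreducible lattice gas that has no mean current and preserves Gibbs measures satisfying the Dobrushin--Shlosman mixing condition. We assume neither reversibility, as in the theorem of Varadhan and Yau, nor a product invariant measure, as in the theorems of Xu and Komoriya. The main step shows that the mean current vanishes if and only if the strong sector condition holds. The diffusion matrix is identified by a min-max formula.

\tableofcontents

\section{Introduction}
We study the large scale behaviour of the particle system on $\{0,1\}^{\Z^d}$ with generator
\begin{equation}\label{gen}
L=\sum_{x\in\Z^d}L_x,\qquad L_x=\tau_xL_0\tau_{-x},\qquad
L_0f(\eta)=\sum_\zeta c(\eta,\zeta)\big(f(\zeta)-f(\eta)\big),
\end{equation}
where $\tau_x$ is the shift on functions, $\tau_x\eta_y=\eta_{x+y}$, and the transitions $\eta\to\zeta$ of $L_0$ rearrange the particles near the origin. Let $\eta(t)$ be the process with generator $N^2L$ on the discrete torus of side $N$. The problem is to show that the empirical measure $\varrho^N_t=N^{-d}\sum_x\eta_x(t)\delta_{x/N}$ converges to the solution of an equation
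\begin{equation}\label{pde}
\partial_t\rho=\dv\big(D(\rho)\nabla\rho\big)\quad\text{in }(0,T)\times\T^d,\qquad \rho(0,\cdot)=\rho_0 .
\end{equation}
See \cite{GPV,KL,Q,V1} for the background and for the non-gradient method.

The reversible case is well understood. It was settled by Funaki, Uchiyama and Yau \cite{FUY} for Bernoulli measures, where a rate is now available \cite{FGW}, and by Varadhan and Yau \cite{VY} for mixing Gibbs measures $\mu_\rho$. To a vector $\alpha\in\R^d$ and a local function $u$, attach the formal sum
\[
U=(\alpha,u)=\sum_x\big((\alpha\cdot x)\eta_x+\tau_xu\big),
\]
whose increments are well defined. With $\chi$ denoting the compressibility, one then has
\begin{equation}\label{GK}
\chi(\rho)\,\alpha\cdot D(\rho)\alpha=\inf_uQ_\rho(\alpha,u),\qquad
Q_\rho(U):=\frac12\,\mu_\rho\Big(\sum_\zeta c(\eta,\zeta)\big(U(\zeta)-U(\eta)\big)^2\Big).
\end{equation}

Without detailed balance one still expects (\ref{pde}), provided the mean current vanishes. Xu \cite{Xu} proved this for the mean zero asymmetric exclusion process, and Komoriya \cite{Ko} for a class of models with speed change. Further irreversible models are treated in \cite{DGG,FGQ}, and bounds on the equilibrium diffusivity of general lattice gases are given in \cite{QV}. All these works concern product invariant measures. Many irreversible dynamics preserve an interacting Gibbs measure \cite{DG}, but to our knowledge the non-gradient problem has remained open for them, weak perturbations of reversible dynamics aside.

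The usual substitute for reversibility is the strong sector condition, which is obtained by splitting the generator into cycles of bounded size \cite{V2,Xu}. No such splitting is given for a general dynamics. We shall derive the sector condition from the vanishing of the current alone, by working on all scales at once.

We now describe the setting. Write $|x|$ for the sup norm on $\Z^d$ and $\La_k=\{|x|\le k\}$. Let $H=\sum_{A\ne\emptyset}\Phi_A\prod_{x\in A}\eta_x$ be a translation invariant Hamiltonian, with $\Phi_A=0$ when ${\rm diam}\,A>R$, where $R\geq1$. Let $H_\La$ be the sum of its terms that meet $\La$. For finite $\La$, a boundary condition $\xi$ and $p\in[0,1]$, the measure $\mu^\xi_{\La,p}$ gives a configuration with $n$ particles in $\La$ the weight $p^n(1-p)^{|\La|-n}e^{-H_\La}/Z^\xi_\La(p)$.

\begin{defn}\rm We call $H$ \emph{mixing} if the following hold uniformly in $\La$ and $\xi$.

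(M1) If $p\in[0,1]$, $A\subset\La$, and $\xi,\xi'$ differ only at $y$, then the marginals on $A$ of $\mu^\xi_{\La,p}$ and $\mu^{\xi'}_{\La,p}$ are within $C|A|e^{-\gamma\,{\rm dist}(y,A)}$ in total variation.

(M2) For $p$ in a fixed complex neighbourhood of $[0,1]$, we have $Z^\xi_\La(p)\ne0$, and $|\mu^\xi_{\La,p}(\ph)|\le C_m\|\ph\|_\infty$ whenever $\ph$ depends on $m$ sites.
\end{defn}
These are two standard forms of the Dobrushin--Shlosman condition \cite{DS}, required at all chemical potentials. They hold for every $H$ when $d=1$, and at high temperature in every dimension. There is then exactly one Gibbs measure $\mu_\rho$ of each density $\rho\in[0,1]$. We write $\bar\ph(\rho)=\mu_\rho(\ph)$, denote the covariance by $\la\cdot\,;\cdot\ra_\rho$, and set $\chi(\rho)=\sum_x\la\eta_0;\eta_x\ra_\rho$. For a nearest neighbour bond $b$, the configuration $\eta^b$ is obtained by exchanging the two occupation numbers of $b$.

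\begin{defn}\rm The generator (\ref{gen}) is \emph{admissible} for $H$ if:

(i) The rate $c(\eta,\zeta)\ge0$ vanishes unless $\eta,\zeta$ agree outside $\La_R$ and have the same number of particles in $\La_R$. On such pairs it depends on finitely many coordinates.

(ii) There is $R'$ such that, for all $\eta$ and $b\ni0$, the configurations $\eta$ and $\eta^b$ are joined by a chain of transitions of the $L_x$, $|x|\le R'$, each having positive rate in at least one direction.

(iii) For some $\rho\in(0,1)$, we have $\mu_\rho(Lf)=0$ for all local $f$.
\end{defn}
For each transition of $L_0$, fix finitely many numbers $\vartheta_{y,i}$, depending only on $\zeta-\eta$, with $\zeta_y-\eta_y=\sum_i(\vartheta_{y-e_i,i}-\vartheta_{y,i})$. The current $W_i=\sum_y\tau_{-y}\sum_\zeta c(\eta,\zeta)\vartheta_{y,i}$ is local and satisfies
\begin{equation}\label{cur}
L\eta_0=\sum_i(\tau_{-e_i}W_i-W_i),\qquad
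J(\rho):=\mu_\rho(W)=\mu_\rho\Big(\sum_\zeta c(\eta,\zeta)\sum_yy\,(\zeta_y-\eta_y)\Big).
\end{equation}
For $U=(\alpha,u)$ and $V=(\beta,v)$, define the (in general non-symmetric) form
\begin{equation}\label{Bdef}
B_\rho(U,V)=-\sum_x\big\la\alpha\cdot W+Lu\,;\,(\beta\cdot x)\eta_x+\tau_xv\big\ra_\rho .
\end{equation}
A \emph{weak solution} of (\ref{pde}) is a distributional solution with values in $[0,1]$, weakly continuous on $[0,T]$, with $\nabla\rho\in L^2((0,T)\times\T^d)$. Here is our main result.

\begin{thm}\label{main}
Let $d\ge1$, let $H$ be mixing, and let $L$ be admissible with $J\equiv0$. There is a bounded, uniformly elliptic, continuous matrix function $D$ on $(0,1)$ with
\begin{equation}\label{minmax}
\chi(\rho)\,\alpha\cdot D(\rho)\alpha=\inf_{u\ {\rm local}}\ \sup_{v\ {\rm local}}\ B_\rho\big((\alpha,u-v),(\alpha,u+v)\big),
\end{equation}
for which the following holds. If $\rho_0:\T^d\to[0,1]$ is measurable and $\varrho_0^N\to\rho_0\,dx$ weakly in probability, then for all $T>0$ and $G\in C(\T^d)$,
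\[
\sup_{t\le T}\Big|\int G\,d\varrho^N_t-\int G(x)\rho(t,x)\,dx\Big|\to0\quad\text{in probability},
\]
where $\rho$ is the unique weak solution of (\ref{pde}).
\end{thm}
Equation (\ref{pde}) involves only the symmetric part of $D$, so (\ref{minmax}) determines it. For an example from \cite{DG}, take $d=2$ and the Ising Hamiltonian at high temperature, and let the particles jump counterclockwise to vacant sites around each plaquette $P$ at rate $e^{H_P}$.

In section 2 we show that a local function whose mean vanishes at all densities has exponentially small canonical expectations. This is used in section 3 to prove that $J\equiv0$ is equivalent to the sector condition. In section 4 we solve the cell problem for $B_\rho$ and decompose the current, uniformly in the density. That section includes a short proof of the structure theorem for closed forms under a Gibbs measure. Theorem \ref{main} is proved in section 5, and uniqueness for (\ref{pde}) in the appendix.

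The positive constants $C,c,\gamma$ may change from line to line. Unless otherwise indicated, they depend only on $H$ and $L$.

\section{Preliminaries on mixing Gibbs measures}
\subsection{Correlations and spectral gap}
We often omit the index $\rho$, and we write $\|\cdot\|$ for the norm of $L^2(\mu_\rho)$ and $\nabla_i\ph=\tau_{e_i}\ph-\ph$. By (M1), if $\ph,\ph'$ depend on the sites of $A,A'$, then
\begin{equation}\label{cov}
|\la\ph;\ph'\ra|\le C|A||A'|\,\|\ph\|_\infty\|\ph'\|_\infty\,e^{-\gamma\,{\rm dist}(A,A')},
\end{equation}
and this persists after conditioning on any set of sites. Moreover, for local $\ph$,
\begin{equation}\label{thermo}
|\mu^\xi_{\La_k,p}(\ph)-\bar\ph(\rho(p))|\le C_\ph e^{-\gamma k},
\end{equation}
where $\rho(p)$ is the density in infinite volume. By (M2) and Vitali's theorem, $\bar\ph(\rho(p))$ extends holomorphically in $p$. By the two-constants theorem, (\ref{thermo}) remains true, with a smaller $\gamma$, on a smaller convex neighbourhood $\mathcal O\subset\mathbb C$ of $[0,1]$.

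We shall often use \emph{sparse conditioning}. Given all the spins outside a set of sites at mutual distances greater than $R$, the spins in that set are independent, with variances comparable to $p(1-p)$. Since $p(1-p)\rho'(p)=\chi$, this gives $c\le\rho'(p)\le C$. Hence $\chi\asymp\rho(1-\rho)$, each $\bar\ph$ is smooth on $[0,1]$, and
\begin{equation}\label{sumrule}
\sum_x\la\ph;\eta_x\ra=\chi\,\bar\ph'(\rho),\qquad
\sum_x(\alpha\cdot x)\la\nabla_i\ph;\eta_x\ra=\alpha_i\,\chi\,\bar\ph'(\rho).
\end{equation}

Let $n_k$ be the number of particles in $\La_k$ and $m_k=n_k/|\La_k|$. Let $E_k$ be the conditional expectation given $n_k$ and the configuration outside $\La_k$, and $E_k^x$ its analogue for $x+\La_k$. These operators do not depend on $\rho$ and map local functions to local functions, and $E_0$ is the identity. Put
\[
\pi_bf(\eta)=f(\eta^b)-f(\eta),\qquad \cE_\La(f)=\sum_{b\subset\La}\|\pi_bf\|^2,\qquad \cE=\cE_{\Z^d}.
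\]
We use the spectral gap theorem of Lu and Yau \cite{LY} (see also \cite{Y}): if $H$ is mixing, then for all $k$ and $f$,
\begin{equation}\label{gap}
E_k(f-E_kf)^2\le Ck^2\sum_{b\subset\La_k}E_k(\pi_bf)^2\quad\text{pointwise}.
\end{equation}

\subsection{Exponential equivalence of ensembles}
Let $\cG$ be the space of local functions $\psi$ with $\bar\psi\equiv0$ on $[0,1]$. Parts (1) and (2) below are of a standard type \cite{CM,LY}. Part (3) is the one that drives the paper.

\begin{thm}\label{ens} Let $\ph$ be local and $k\ge1$.
\begin{enumerate}
\item $E_k\ph\le\max\bar\ph+C_\ph k^{-d/2}$.
\item If $\bar\ph(\rho)=\bar\ph'(\rho)=0$, then $\|E_k\ph\|_{L^2(\mu_\rho)}\le C_\ph k^{-d}$.
\item If $\ph\in\cG$, then $\|E_k\ph\|_\infty\le C_\ph e^{-\gamma k}$.
\end{enumerate}
\end{thm}
\textbf{Proof.} We may take $k$ large. Fix $\eta$, and set $v=|\La_k|$ and $n=n_k(\eta)$. Choose $p$ so that $P=\mu^\eta_{\La_k,p}$ satisfies $P(n_k)=n$, and put $r=\rho(p)$ and $s^2=vp(1-p)$. If $n\in\{0,v\}$, then $E_k\ph(\eta)=\bar\ph(r)$. Assume then that $0<n<v$, so that $s\ge c$. Sparse conditioning gives $\sigma^2:={\rm Var}_P(n_k)\ge cs^2$ and
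\begin{equation}\label{char}
|P(e^{\ii tn_k})|\le e^{-cs^2t^2},\qquad |P(\ph e^{\ii tn_k})|\le\|\ph\|_\infty e^{-cs^2t^2}\qquad(|t|\le\pi).
\end{equation}
Let $p_t=pe^{\ii t}/(1-p+pe^{\ii t})$. For a small fixed $t_0$, call $t\in[-\pi,\pi]$ \emph{good} if $|t|\le t_0$ or $p(1-p)\le t_0$. For good $t$ we have $|p_t-p|\le2p(1-p)|t|$, $p_t\in\mathcal O$, and
\[
P(e^{\ii tn_k})=(1-p+pe^{\ii t})^v\,\frac{Z(p_t)}{Z(p)},\qquad
P(\ph e^{\ii tn_k})=P(e^{\ii tn_k})\,\mu^\eta_{\La_k,p_t}(\ph).
\]
The function $Z=Z^\eta_{\La_k}$ has no zeros near $[0,1]$, satisfies $|Z|\le e^{Cv}$ there, and is at least $e^{-Cv}$ on $[0,1]$. By the Borel--Carath\'eodory inequality, the derivatives of $\log Z$ are $O(v)$ on $\mathcal O$. Therefore the derivatives of orders $2,3,4$ of $\log P(e^{\ii tn_k})$ are $O(s^2)$ for $|t|\le t_0$.

We claim that $P(n_k=n)\ge c/s$. By Fourier inversion, (\ref{char}) and dominated convergence, $\sigma P(n_k=n)\to(2\pi)^{-1/2}$ as $s\to\infty$, uniformly in the other parameters. For bounded $s$, we may assume $p\le1/2$ by exchanging particles and holes. Then $n\asymp vp\asymp1$, and $|H_{\La_k}|\le Cn_k$ gives
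\[
P(n_k=n)\ge\binom vn p^n(1-p)^{v-n}e^{-Cn}(1-p+pe^C)^{-v}\ge c .
\]
This proves the claim. Now write
\[
E_k\ph(\eta)-\bar\ph(r)=\frac1{2\pi P(n_k=n)}\int_{-\pi}^\pi P\big((\ph-\bar\ph(r))e^{\ii t(n_k-n)}\big)\,dt .
\]
If $t$ is not good, the integrand is $O(e^{-cv})$. If $t$ is good, (\ref{thermo}) bounds it by
\[
e^{-cs^2t^2}\big(|\bar\ph(\rho(p_t))-\bar\ph(\rho(p))|+C_\ph e^{-\gamma k}\big).
\]
For $\ph\in\cG$ the holomorphic extension of $\bar\ph$ vanishes, and (3) follows. In general, Taylor's formula gives
\[
|E_k\ph-\bar\ph(r)|\le C_\ph\big(|\bar\ph'(r)|\,v^{-1/2}+v^{-1}\big),
\]
which implies (1). Under the hypothesis of (2), it gives $|E_k\ph|\le C_\ph(|r-\rho|^2+v^{-1})$. Since $\partial_p\,\mu^\eta_{\La_k,p}(n_k)\ge cv$, we have $|r-\rho|\le Cv^{-1}|n_k-\mu_\rho(n_k\,|\,\eta_{\La_k^c})|$. The cumulant bounds above then yield $\mu_\rho(|r-\rho|^4)\le Cv^{-2}$, which proves (2). \fin

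\section{The sector condition for lattice gases with no mean current}
\begin{thm}\label{sector} Let $H$ be mixing and $L$ admissible. The following are equivalent:
\begin{enumerate}
\item $J\equiv0$.
\item There is $C$ such that $|\mu_\rho(f'Lf)|\le C\,\cE(f)^{1/2}\cE(f')^{1/2}$ for all $\rho\in(0,1)$ and all local $f,f'$.
\item The same inequality holds with a constant depending on $\rho$.
\end{enumerate}
\end{thm}
We first put invariance in a local form. Let $L^*$ be the generator with rates $c^*(\eta,\zeta)=c(\zeta,\eta)e^{H(\eta)-H(\zeta)}$, and define the local function $g(\eta)=\sum_\zeta(c^*(\eta,\zeta)-c(\eta,\zeta))$. For all $\rho$,
\begin{equation}\label{adj}
\mu(f'L_0f)=\mu(fL_0^*f')+\mu(gff').
\end{equation}
In particular $\mu(L_0f)=\mu(gf)$. Taking $f=E_Rg$ shows that $E_Rg=0$. For Bernoulli measures, the representation in the next lemma is the divergence condition of \cite{QV}.

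\begin{lem}\label{div} There are local $h_i$ with $g=\sum_i\nabla_ih_i$, and $J_i=\chi\,\bar h_i'$. All the $\mu_\rho$ are invariant, as are the Gibbs measures on large tori, and $\mu(f'Lf)=\mu(fL^*f')$ for local $f,f'$.
\end{lem}
\textbf{Proof.} At the density in (iii), $\sum_x\la g;\tau_xg\ra=\mu(Lg)=0$. Hence $\sum_{x\in\La_n}\tau_xg$ has variance $o(n^d)$. By conditioning outside a sufficiently sparse sublattice, this variance is at least $cn^d\|\Delta\|^2$, where $\Delta$ is the change in $\sum_x\tau_xg$ when $\eta_0$ goes from $0$ to $1$. Thus $\Delta=0$. If $g=\sum_Ag_A\prod_{x\in A}\eta_x$, this says that $\sum_xg_{A+x}=0$ for every $A\ne\emptyset$. As $\mu(g)=0$, the representation of $g$ follows.

For every $\rho$, the sum $\mu(Lf)=\sum_x\la f;\tau_xg\ra$ now telescopes to zero, and likewise on a torus. Summing the translates of (\ref{adj}) identifies the adjoint. Finally, $J=\mu(L_0\sum_yy\eta_y)=\sum_yy\la g;\eta_y\ra$, and we apply (\ref{sumrule}). \fin

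A local rearrangement of the particles changes $\mu_\rho$ by a factor that is bounded independently of $\rho$. By (i), (ii) and the Cauchy--Schwarz inequality along chains of transitions, we get
\begin{equation}\label{comp}
c\,\cE(f)\le-\mu(fLf)\le C\cE(f),\qquad Q_\rho(U)\ge c\sum_i\|\pi_{\{0,e_i\}}U\|^2 .
\end{equation}
The first pair of bounds also holds on large tori. It shows that (2) is the usual strong sector condition.

\pf{Proof of Theorem \ref{sector}.} Assume (1). By Lemma \ref{div} we may subtract constants so that $h_i\in\cG$. Put $M=\cE(f)^{1/2}\cE(f')^{1/2}$. By (\ref{gap}),
\begin{equation}\label{sumgap}
\sum_x\|f-E_k^xf\|^2\le Ck^{d+2}\cE(f),
\end{equation}
and similarly for $f'$. For a local $q$ with $E_kq=0$, define
\[
T_k(q)=\sum_x\mu\big(\tau_xq\cdot f\cdot E^x_kf'\big).
\]
A term vanishes unless $x+\La_k$ meets the support of $f$ or $f'$. Since $L_x$ kills $E^x_Rf$ and commutes with multiplication by $E_R^xf'$,
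\[
\mu(f'Lf)=\sum_x\mu\big((f'-E^x_Rf')\,L_x(f-E^x_Rf)\big)+T_R(g).
\]
The sum is at most $CM$ in absolute value. To estimate $T_R(g)$, observe that if $E_kq=0$, then
\begin{align*}
T_k(q)-T_{k+1}(q)&=\sum_x\mu\big(\tau_xq\,(f-E^x_kf)\,(E^x_kf'-E^x_{k+1}f')\big),\\
T_{k+1}(\nabla_iq)&=\sum_x\mu\big(\tau_xq\,(f-E^x_kf)\,(E^{x-e_i}_{k+1}f'-E^x_{k+1}f')\big).
\end{align*}
Indeed, in each line the last factor is invariant under $E^x_k$, which allows us to subtract $E^x_kf$ from $f$. By (\ref{sumgap}), both expressions are bounded by $Ck^{d+2}\|q\|_\infty M$.

Set $g_k=\sum_i\nabla_iE_kh_i$, so that $g_0=g$. Since $E_{k+1}(g-g_k)=0$, we have $E_{k+R}g_k=0$. With $l=k+R$ and $q_i=E_kh_i-E_{k+1}h_i$, we also have $E_lq_i=0$, and
\[
T_l(g_k)-T_{l+1}(g_{k+1})=\big(T_l(g_k)-T_{l+1}(g_k)\big)+\sum_iT_{l+1}(\nabla_iq_i).
\]
By Theorem \ref{ens}(3), this is bounded by $Cl^{d+2}e^{-\gamma k}M$, which is summable in $k$. Also $|T_l(g_k)|\le C_{f,f'}\,l^de^{-\gamma k}\to0$. Hence $|T_R(g)|\le CM$, which is (2).

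Clearly (2) implies (3). Assume (3), and take $f=\sum_xG_1(x/n)\eta_x$ and $f'=\sum_xG_2(x/n)\eta_x$ with $G_1,G_2\in C_c^\infty(\R^d)$. Then $M=O(n^{d-2})$, while (\ref{cur}) and (\ref{sumrule}) give $n^{1-d}\mu(f'Lf)\to\chi J'(\rho)\cdot\int G_2\nabla G_1$. So $J'\equiv0$, and $J(0)=0$ gives (1). \fin

\section{A variational approach to the diffusion matrix}
\subsection{Closed forms and their duality with $\cG$}
Let $\rho\in(0,1)$. For $\omega\in L^2(\mu_\rho)^d$ and $b=\{x,x+e_i\}$, put $\omega_b=\tau_x\omega_i$. A \emph{primitive} of $\omega$ on $\La$ is a function $F\in L^2(\mu_\rho)$ with $\pi_bF=\omega_b$ for all $b\subset\La$. We call $\omega$ \emph{closed} if it has a primitive on every $\La_k$. There is then exactly one such primitive $F_k$ with $E_kF_k=0$, and $\|F_k\|\le Ck^{1+d/2}\|\omega\|$ by (\ref{gap}). In particular the closed forms constitute a Hilbert space $\cC_\rho$.

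Let $\psi\in\cG$. Two primitives on $\La_k$ differ by an $E_k$-invariant function, so $\mu(\psi(F_{k+1}-F_k))=\mu(F_{k+1}E_k\psi)$. By Theorem \ref{ens}(3), the limit $\la\psi,\omega\ra:=\lim_k\mu(\psi F_k)$ exists. For the same reason, every primitive $F$ on $x+\La_k$ satisfies
\begin{equation}\label{pair}
|\mu(F\,\tau_x\psi)-\la\psi,\omega\ra|\le C_\psi e^{-\gamma k}(\|\omega\|+\|F\|).
\end{equation}
Let $[\psi]_\rho$ be the norm of the functional $\la\psi,\cdot\ra$ on $\cC_\rho$, and set $[\psi]_0=[\psi]_1=0$. Then
\begin{equation}\label{norm}
[\psi]_\rho\le C\sum_{k\ge0}(k+1)^{1+d/2}\|E_k\psi\|\le C_\psi\sqrt\chi,\qquad [E_k\psi]_\rho\le C_\psi e^{-\gamma k}.
\end{equation}
The factor $\sqrt\chi$ appears because $E_k\psi$ vanishes on the empty and the full configurations, and hence outside an event of probability $C_\psi(k+1)^d\chi$.

For $U=(\alpha,u)$, the form $dU=(\pi_{\{0,e_i\}}U)_i$ is closed, with truncations of $U$ as primitives. So (\ref{pair}) gives
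\begin{equation}\label{pairU}
\la\psi,dU\ra=\sum_x\la\psi;(\alpha\cdot x)\eta_x+\tau_xu\ra .
\end{equation}
Define the \emph{slope} of $\omega$ by $s_i(\omega)=\chi^{-1}\la\nabla_i\eta_0,\omega\ra$. By (\ref{sumrule}) and (\ref{norm}),
\begin{equation}\label{slope}
s(d(\alpha,u))=\alpha,\qquad \sqrt\chi\,|s(\omega)|\le C\|\omega\|,\qquad \|d(\alpha,0)\|\le C\sqrt\chi\,|\alpha|.
\end{equation}

A \emph{flow} is a finite family $\phi=(\phi_b)$ of local functions. We set $\dv\phi=\sum_b\pi_b^*\phi_b$ and $\hat\phi_i=\sum_x\tau_{-x}\phi_{\{x,x+e_i\}}$. Here $\pi_b^*f=e^{-\pi_bH}f(\eta^b)-f$ is the adjoint of $\pi_b$, which does not depend on $\rho$.

\begin{lem}\label{flow} For $\psi\in\cG$, the function $\rho\mapsto[\psi]_\rho$ is upper semicontinuous on $[0,1]$. If $E_k\psi=0$ for some $k$ and $\sup_\rho[\psi]_\rho<\delta$, then $\psi=\dv\phi$ for a flow with $\sup_\rho\mu_\rho(|\hat\phi|^2)<\delta^2$.
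\end{lem}
\textbf{Proof.} Freeze the spins outside $\La_k$. The map $F\mapsto(\pi_bF)_{b\subset\La_k}$ then acts between finite dimensional spaces. Its kernel consists of the functions of $n_k$, and its adjoint is $\dv$, which involves finitely many frozen spins. So any local $\psi$ with $E_k\psi=0$ is the divergence of a flow $\phi$, and then $\la\psi,\omega\ra=\mu(\hat\phi\cdot\omega)$.

The range of the same map is the orthogonal complement of $\ker\dv$, and this kernel is stable under multiplication by local functions of the frozen spins. Hence $\omega$ is closed if and only if it is orthogonal to $\hat z$ for every flow $z$ with $\dv z=0$. By the projection theorem,
\[
[\psi]_\rho=\inf\{\mu_\rho(|\hat\phi|^2)^{1/2}:\ \dv\phi=\psi\}.
\]
This also holds at $\rho=0,1$, since $\phi_b$ may be set to zero where $\eta^b=\eta$. Upper semicontinuity follows, and it extends to $\cG$ by (\ref{norm}) applied to $\psi=(\psi-E_k\psi)+E_k\psi$.

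For the last claim, choose a finite smooth partition of unity $(\theta_l)$ on $[0,1]$ and flows $\phi^l$ with divergence $\psi$ such that $\mu_\rho(|\hat\phi^l|^2)<\delta^2$ on the support of $\theta_l$. Let $\phi=\sum_l\theta_l(m_\ell)\phi^l$. For large $\ell$, the exchanges involved do not change $m_\ell$, so $\dv\phi=\psi$. Moreover $\|\hat\phi-\sum_l\theta_l(\rho)\hat\phi^l\|=O(\ell^{-d/2})$ uniformly in $\rho$. \fin

\subsection{Approximation of closed forms}
The next statement is the structure theorem on which the method of \cite{V1,FUY,VY} rests, and we prove it in the form we need. The cut-off by conditional expectations comes from these papers. We normalize the primitive so that the boundary terms tend weakly to zero, which spares us their identification.

\begin{thm}\label{closed} Every $\omega\in\cC_\rho$ is a limit of forms $d(s(\omega),u)$ with $u$ local. Consequently, for every local $h$,
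\begin{equation}\label{gradh}
\la\nabla_ih,\omega\ra=\chi\,\bar h'(\rho)\,s_i(\omega).
\end{equation}
\end{thm}
\textbf{Proof.} The second claim follows from the first, (\ref{pairU}) and (\ref{sumrule}). For the first we may assume $s(\omega)=0$. In this proof, constants may depend on $\rho$, $\omega$ and the test functions.

\emph{Step 1: normalization.} Let $F=F_{4n}$. By (\ref{pair}) with $\psi=\nabla_i\eta_0$, there is a number $a_n$ with $\la F;\eta_x\ra=a_n+o(1)$ uniformly on $\La_{3n}$. Averaging over $x$ gives $|a_n|\le Cn^{-d/2}\|F\|+o(1)\le Cn$. Subtract $a_n\chi^{-1}\sum_{x\in\La_{4n}}(\eta_x-\rho)$ from $F$. The new $F$ is a centered primitive on $\La_{4n}$ with
\[
\|F\|\le Cn^{1+d/2},\qquad \max_{|x|\le3n}|\la F;\eta_x\ra|=o(1).
\]
We claim that, for every local $\ph$,
\begin{equation}\label{sub}
\max_{|x|\le2n+1}|\la F;\tau_x\ph\ra|=o(n).
\end{equation}
After subtracting an affine function of $\eta_0$, we may assume $\bar\ph(\rho)=\bar\ph'(\rho)=0$. Apply (\ref{pair}) to $\nabla_i\ph$ and to $\ph-E_k\ph$. On $\La_{3n}$, the function $x\mapsto\mu(F\tau_x\ph)$ is then $C$-Lipschitz and within $C_k$ of $\mu(F\tau_xE_k\ph)$. Also $\sum_y|\la E_k\ph;\tau_yE_k\ph\ra|\le Ck^{-d}$, by Theorem \ref{ens}(2) for $|y|\le4k$ and by (\ref{cov}) otherwise. Averaging over $x+\La_{\e n}$, we obtain
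\[
|\mu(F\tau_x\ph)|\le C\e n+C_k+C\|F\|(\e nk)^{-d/2}.
\]
Divide by $n$, and let $n\to\infty$, $k\to\infty$ and $\e\to0$, in that order. This gives (\ref{sub}).

\emph{Step 2: cut-off.} Let $G_r=\mu(F\,|\,\eta_{\La_r})$ and
\[
u_n=Z_n^{-1}\sum_{r=n}^{2n}G_r,\qquad Z_n=\sum_{r=n}^{2n}|\La_r|\asymp n^{d+1}.
\]
Fix $i$ and write $\pi_x=\pi_{\{x,x+e_i\}}$. The $i$-th component of $d(0,u_n)$ is $Z_n^{-1}\sum_{r,x}\tau_{-x}\pi_xG_r$. The terms with $|x|>r+1$ vanish. The operator $\pi_x$ commutes with conditioning on any set of sites containing $x+\La_{R+1}$. So the terms with $|x|<r-R$ equal $\mu(\omega_i\,|\,\eta_{\La_r-x})$, and their contribution tends to $\omega_i$ in $L^2$. There remains
\[
\beta_n=Z_n^{-1}\sum_{(r,x)\in S}\tau_{-x}\pi_xG_r,\qquad S=\{(r,x):\ n\le r\le2n,\ r-R\le|x|\le r+1\}.
\]
Here $|S|\le Cn^d$, and each $x$ occurs a bounded number of times. The weak and strong closures of a subspace coincide, so it suffices to show that $\beta_n\rightharpoonup0$.

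\emph{Step 3: $\beta_n$ is bounded.} For $(r,x)\in S$, let $Y_{r,x}=\mu(F\,|\,\eta_{\La_r\cup(x+\La_{R+1})})-G_r$. Then $\|\pi_xG_r\|\le\|\omega\|+C\|Y_{r,x}\|$. Given $\eta_{\La_r}$, the variable $Y_{r,x}$ is centered and depends on a bounded number of spins, so its conditional $L^\infty$ and $L^2$ norms are comparable. The conditional version of (\ref{cov}) therefore gives $\|\sum_xY_{r,x}\|^2\le C\sum_x\|Y_{r,x}\|^2$. On the other hand,
\[
\sum_x\|Y_{r,x}\|^2=\mu\Big((G_{r+R+2}-G_r)\sum_xY_{r,x}\Big).
\]
Hence $\sum_x\|Y_{r,x}\|^2\le C\|G_{r+R+2}-G_r\|^2$. As $(G_r)$ is a martingale, $\sum_S\|Y_{r,x}\|^2\le C\|F\|^2$. Thus $\|\beta_n\|\le Cn^{-d-1}(n^d+n^{d/2}\|F\|)\le C$.

\emph{Step 4: $\beta_n$ tends weakly to zero.} Let $f$ be local and $\ph=\pi_0^*f$, which is centered. Then
\[
\mu(f\beta_n)=Z_n^{-1}\sum_S\mu(F\ph_{r,x}),\qquad \ph_{r,x}=\mu(\tau_x\ph\,|\,\eta_{\La_r}).
\]
Let $\ph^K_{r,x}=\mu(\tau_x\ph\,|\,\eta_{\La_r\cap(x+\La_K)})$. For fixed $K$, these are translates of finitely many local functions. So $Z_n^{-1}\sum_S\mu(F\ph^K_{r,x})\to0$ by (\ref{sub}).

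The increment $\ph^{K+1}_{r,x}-\ph^K_{r,x}$ is centered and depends on the sites of $x+\La_{K+1}$. It is bounded by $Ce^{-\gamma K}$, by (M1) in the volume $(x+\La_K)\setminus\La_r$. By (\ref{cov}), the sum of these increments over $S$ has norm at most $Cn^{d/2}e^{-\gamma K}$, with a smaller $\gamma$. Summing the tail of this series gives $\limsup_n|\mu(f\beta_n)|\le Ce^{-\gamma K}$ for every $K$. Together with Step 3, this proves the theorem. \fin

\subsection{The cell problem and the decomposition of the current}
From now on $J\equiv0$, so that $W_i\in\cG$. Note that $Lu\in\cG$ for local $u$, by Lemma \ref{div}.

\begin{thm}\label{fd} There is a bounded, uniformly elliptic, continuous $D$ on $(0,1)$ that satisfies (\ref{minmax}) and has the following property. Let $A(\rho)=\int_0^\rho D$. For every $\delta>0$, there are local functions $u_i,h_{ij}$ with
\[
\sup_\rho\Big[W_i+\sum_j\nabla_jh_{ij}-Lu_i\Big]_\rho<\delta,\qquad \sup_\rho|\bar h_{ij}(\rho)-A_{ij}(\rho)|<\delta .
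\]
\end{thm}
This is a consequence of the following proposition.

\begin{pro}\label{form} The quantity $B_\rho(U,V)$ depends only on $dU$ and $dV$. It extends to a bilinear form $B$ on $\cC_\rho$ such that, uniformly in $\rho$,
\[
|B(\omega,\omega')|\le C\|\omega\|\|\omega'\|,\qquad B(\omega,\omega)\ge c\|\omega\|^2 .
\]
In particular $[Lu]_\rho\le C\|d(0,u)\|$.
\end{pro}
\textbf{Proof.} Let $U=(\alpha,u)$ and $V=(\beta,v)$. By (\ref{pairU}), $B_\rho(U,V)=-\la\alpha\cdot W+Lu,dV\ra$. The current $W^*$ of $L^*$ has mean $-J=0$. From $\la Lu;\eta_x\ra=\la u;L^*\eta_x\ra$ and a summation by parts,
\[
-B_\rho(U,V)=\la\alpha\cdot W,dV\ra+\la\beta\cdot W^*,d(0,u)\ra+\sum_x\la Lu;\tau_xv\ra .
\]
Apply Theorem \ref{sector} to $\sum_{x\in\La_n}\tau_xu$ and $\sum_{x\in\La_n}\tau_xv$, divide by $|\La_n|$, and let $n\to\infty$. This bounds the last term by $C\|d(0,u)\|\|d(0,v)\|$. By (\ref{slope}), $\sqrt\chi|\alpha|+\|d(0,u)\|\le C\|dU\|$, and likewise for $V$. With (\ref{norm}) we obtain $|B_\rho(U,V)|\le C\|dU\|\|dV\|$, and Theorem \ref{closed} gives the extension.

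In view of (\ref{comp}), coercivity will follow from the identity $B_\rho(U,U)=Q_\rho(U)$. To prove it, let $a_\pm=u\pm\ii\e^{-1}\eta_0$ and $f=\sum_{x\in\La_n}e^{-\ii\e\alpha\cdot x}\tau_xa_+$. Expand $\mu(L|f|^2)=0$, divide by $|\La_n|$, and let $n\to\infty$. With the covariance extended bilinearly, (\ref{cur}) gives
\[
-{\rm Re}\sum_xe^{\ii\e\alpha\cdot x}\la\psi_\e;\tau_xa_-\ra
=\frac12\mu\Big(\sum_\zeta c(\eta,\zeta)\Big|\sum_xe^{-\ii\e\alpha\cdot x}\big(\tau_xa_+(\zeta)-\tau_xa_+(\eta)\big)\Big|^2\Big),
\]
where $\psi_\e=Lu+\ii\e^{-1}\sum_j(e^{-\ii\e\alpha_j}-1)W_j$. As $\e\to0$, we have $\psi_\e\to Lu+\alpha\cdot W$. Since $\sum_x\la\psi_\e;\eta_x\ra=0$ by (\ref{sumrule}), the left side tends to $B_\rho(U,U)$. Since $\sum_x(\zeta_x-\eta_x)=0$, the right side tends to $Q_\rho(U)$. \fin

\pf{Proof of Theorem \ref{fd}.} \emph{Definition of $D$.} Let $\cC^0_\rho$ be the space of closed forms of slope zero, which is the closure of the $d(0,u)$. By the Lax--Milgram lemma, for each $\alpha$ there is a unique $\omega^\alpha\in\cC_\rho$ of slope $\alpha$ with $B(\cdot,\omega^\alpha)=0$ on $\cC^0_\rho$. Equivalently, $\la Lu,\omega^\alpha\ra=0$ for all local $u$. Define
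\[
\chi\,(D(\rho)\alpha)_i=-\la W_i,\omega^\alpha\ra .
\]
Then $\chi\,\alpha\cdot D\alpha=B(d(\alpha,0),\omega^\alpha)=B(\omega^\alpha,\omega^\alpha)\ge c\|\omega^\alpha\|^2\ge c\chi|\alpha|^2$. On the other hand, $\chi|D\alpha|\le C\sqrt\chi\|\omega^\alpha\|$ by (\ref{norm}). So $D$ is uniformly elliptic and bounded, and $\|\omega^\alpha\|\asymp\sqrt\chi|\alpha|$.

\emph{The min-max formula.} We argue as for other non-symmetric cell problems \cite{FP,LOY}. Let $\omega^*$ be the form of slope $\alpha$ with $B(\omega^*,\cdot)=0$ on $\cC^0_\rho$. Put
\[
z=d(\alpha,u)-\tfrac12(\omega^\alpha+\omega^*),\qquad z'=d(0,v)-\tfrac12(\omega^\alpha-\omega^*).
\]
Both range over dense subsets of $\cC^0_\rho$, and the expression in (\ref{minmax}) equals
\[
B(\omega^*+z-z',\,\omega^\alpha+z+z')=\chi\,\alpha\cdot D\alpha+B(z-z',z+z').
\]
The supremum over $z'$ of the last term lies between $0$ and $C\|z\|^2$. This proves (\ref{minmax}).

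\emph{Continuity.} Fix $i$, and let $D_i$ be the $i$-th row of $D$. The $\omega^\alpha$ are exactly the closed forms annihilated by all the $Lu$. So, for $a\in\R^d$, Hilbert space duality gives
\begin{equation}\label{null}
I_\rho(a):=\inf_u\,[W_i+a\cdot\nabla\eta_0-Lu]_\rho=\sup_{\alpha\ne0}\frac{\chi\,(a-D_i(\rho))\cdot\alpha}{\|\omega^\alpha\|}\asymp\sqrt\chi\,|a-D_i(\rho)| .
\end{equation}
Thus $D_i(\rho)$ is the zero of a non-negative functional that controls the distance to it. As for the selfdual Lagrangians of \cite[section 2]{GMZ}, an upper bound on such functionals suffices for the convergence of their zeros. Lemma \ref{flow} gives $\limsup_{r\to\rho}I_r(D_i(\rho))\le I_\rho(D_i(\rho))=0$, so $D$ is continuous on $(0,1)$.

\emph{A corrector for all densities.} For fixed $u$, the function $\rho\mapsto[W_i+D_i(\rho)\cdot\nabla\eta_0-Lu]_\rho$ is upper semicontinuous on $[0,1]$ and vanishes at the endpoints. By (\ref{null}), there are a finite smooth partition of unity $(\theta_l)$ and local functions $v_l$ such that this function, with $u=v_l$, is less than $\delta$ on the support of $\theta_l$. By convexity, $u^\rho=\sum_l\theta_l(\rho)v_l$ satisfies the same bound at $\rho$.

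Let $(q_y)$ be a probability vector on $\Z^d$, supported in $\La_\ell$, with $|q_{y+e_j}-q_y|\le C\ell^{-d-1}$. Set $\tilde m=\sum_yq_y\eta_y$ and $u_i=\sum_l\theta_l(\tilde m)v_l$. Then
\[
\pi_b\tau_x(u_i-u^\rho)=\sum_l\big(\theta_l(\tau_x\tilde m)-\theta_l(\rho)\big)\pi_b\tau_xv_l+\sum_l(\tau_xv_l)(\eta^b)\,\pi_b\theta_l(\tau_x\tilde m).
\]
The first sum is nonzero for a bounded number of $x$ and has norm $O(\ell^{-d/2})$. The second is nonzero for $O(\ell^d)$ values of $x$ and is $O(\ell^{-d-1})$. By Proposition \ref{form}, $[L(u_i-u^\rho)]_\rho\to0$ uniformly in $\rho$ as $\ell\to\infty$.

\emph{The functions $h_{ij}$.} Since $D$ is bounded and continuous on $(0,1)$, there is a polynomial $P$ with $P(0)=0$ and $\sup\sqrt\chi\,|P'-D_{ij}|<\delta$. In $P$, replace each $\rho^m$ by $\eta_{ne_1}\eta_{2ne_1}\cdots\eta_{mne_1}$, and call the result $h_{ij}$. As $n\to\infty$, $\bar h_{ij}\to P$ by (\ref{cov}). The convergence holds in $C^1[0,1]$ by (M2) and Vitali's theorem. For large $n$, (\ref{gradh}) and (\ref{slope}) give $[\nabla_jh_{ij}-D_{ij}(\rho)\nabla_j\eta_0]_\rho\le C\delta$. Also $|\bar h_{ij}-A_{ij}|\le C\delta$, because $\chi^{-1/2}$ is integrable. As $\delta$ was arbitrary, the theorem follows. \fin

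\section{The hydrodynamic limit}
We follow the entropy scheme of \cite{GPV,V1}. Theorem \ref{ens}(3) also yields the two-block estimate, without any moving particle lemma.

\subsection{Static estimates}
Let $\nu$ be the probability measure proportional to $e^{-H}$ on configurations of the torus of side $N$, and let $\Av_x$ be the average over its sites. In this section $\cE$ is computed under $\nu$. For large $N$ and $k\le N/4$, the $E^x_k$ are conditional expectations under $\nu$. We denote by $w$ any real function with $\nu(w^2)=1$, and put $\cD=N^{2-d}\cE(w)$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in $w$ and in $G$ in bounded subsets of $C^1(\T^d)$. We write $G_x=G(x/N)$.

\begin{pro}\label{static} Let $\psi\in\cG$, let $h$ be local, and let $\delta>0$.
\begin{enumerate}
\item $N|\Av_xG_x\,\nu(w^2\tau_x\psi)|\le C_\psi(\Av_xG_x^2)^{1/2}\,\cD^{1/2}+o(1)$.
\item If $\sup_\rho[\psi]_\rho<\delta$, then $N|\Av_xG_x\,\nu(w^2\tau_x\psi)|\le(3\delta\|G\|_\infty+o(1))(1+\cD)$.
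\item For all sufficiently small $\e>0$,
\[
\big|\Av_xG_x\,\nu\big(w^2\tau_x(h-\bar h(m_{\e N}))\big)\big|\le(\delta\|G\|_\infty+o(1))(1+\cD).
\]
\end{enumerate}
\end{pro}
\textbf{Proof.} Let $\kappa_x=N\sum_{1\le k\le N/4}k^{-d-2}\cE_{x+\La_k}(w)^{1/2}$. By Minkowski's inequality, $\Av_x\kappa_x^2\le C\cD$. If $E^x_kq=0$, then (\ref{gap}) gives
\begin{equation}\label{basic0}
|\nu(qw^2)|=\big|\nu\big(q\,(w^2-(E^x_kw)^2)\big)\big|\le C\|q\|_\infty k^{d+3}\kappa_x/N .
\end{equation}
Let $0\le k\le K\le N/4$, and let $a=E^x_Ka$ with $|a|\le1$. Write $E_k\psi=\sum_{l=k}^{K-1}(E_l\psi-E_{l+1}\psi)+E_K\psi$. By (\ref{basic0}) and Theorem \ref{ens}(3),
\begin{equation}\label{basic}
|\nu(aw^2\tau_xE_k\psi)|\le C_\psi\big(e^{-\gamma k}\kappa_x/N+e^{-\gamma K}\big).
\end{equation}
Taking $a=1$, $k=0$ and $K=\lfloor N/4\rfloor$ gives (1). Applying (\ref{basic0}) to $\tau_x(\ph-E_k\ph)$, and using Theorem \ref{ens}(1), we also get the one-block estimate
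\begin{equation}\label{one}
\Av_x\nu(w^2\tau_x\ph)\le\max\bar\ph+o(1)(1+\cD)\qquad\text{for every local }\ph .
\end{equation}

For (2), take $k$ large. By (\ref{basic}), the contribution of $E_k\psi$ is at most $\delta\|G\|_\infty\cD^{1/2}+o(1)$. By (\ref{norm}) and Lemma \ref{flow}, $\psi-E_k\psi=\dv\phi$ with $\sup_\rho\mu_\rho(|\hat\phi|^2)<\delta^2$. Move each $\pi_b^*$ onto $w^2$, and shift the argument of $G$ by a bounded amount. Up to an error $O(\cD^{1/2}/N)$, the contribution of $\dv\phi$ is then
\[
N\Av_xG_x\sum_i\nu\big(\tau_x\hat\phi_i\cdot\pi_{\{x,x+e_i\}}(w^2)\big).
\]
Now $\pi_b(w^2)=2w\pi_bw+(\pi_bw)^2$. The second term contributes $O(\cD/N)$. The first contributes at most $2\|G\|_\infty\cD^{1/2}(\Av_x\nu(w^2\tau_x|\hat\phi|^2))^{1/2}$, and (\ref{one}) gives (2).

For (3), let $q_y=(m_\ell-\tau_ym_\ell)^2$ and $K>2\ell+2$. For $|y|\le K$, (\ref{one}) applies to $q_y$, and $\max\bar q_y\le C\ell^{-d}$. For $K\le|y|\le N/4$, we use
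\[
q_{y+e_i}-q_y=\tau_y\nabla_i(m_\ell^2)-2m_\ell\,\tau_y\nabla_im_\ell .
\]
Both gradients lie in $\cG$, and $m_\ell$ is invariant under $E^y_{\lfloor|y|/2\rfloor}$. So (\ref{basic}) gives
\[
\Av_x|\nu(w^2\tau_x(q_{y+e_i}-q_y))|\le C_\ell\big(\cD^{1/2}/N+e^{-\gamma|y|}\big).
\]
Summing along a shortest lattice path from $\La_K$ to $y$, we obtain, for all $|y|\le\e N$,
\[
\Av_x\nu(w^2\tau_xq_y)\le C\ell^{-d}+C_\ell\big(\e\cD^{1/2}+e^{-\gamma K}\big)+o(1)(1+\cD).
\]
If we choose $\ell$, then $K$, then $\e$, the right side becomes an arbitrarily small multiple of $1+\cD$.

In (3) we may replace $h$ by $h_\ell=|\La_\ell|^{-1}\sum_{y\in\La_\ell}\tau_yh$, at a cost $o(1)$. By (\ref{one}) we may next replace $h_\ell$ by $\bar h(m_\ell)$, since $\mu_\rho|h_\ell-\bar h(m_\ell)|\le C_h\ell^{-d/2}$. Finally, $\bar h$ is Lipschitz and $|m_\ell-m_{\e N}|\le|\La_{\e N}|^{-1}\sum_{y\in\La_{\e N}}q_y^{1/2}+o(1)$. The Cauchy--Schwarz inequality completes the proof. \fin

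\subsection{Convergence of the empirical measure}
By (\ref{comp}), $-\nu(wLw)\ge c_0\cE(w)$ for some $c_0>0$. The static estimates are transferred to the process by the following lemma.

\begin{lem}\label{FK} There is $C_1$ with the following property. Let $V_t(\eta)$ be bounded and piecewise continuous in $t$, with $\nu(V_tw^2)\le c_0\cD+\lambda(t)$ for all $w$. Then, for any initial law,
\[
\mathbb P\Big(\int_0^TV_t(\eta(t))\,dt\ge\int_0^T\lambda(t)\,dt+C_1\Big)\le e^{-N^d}.
\]
\end{lem}
\textbf{Proof.} The quadratic form of $N^2L+N^dV_t$ in $L^2(\nu)$ is at most $N^d\lambda(t)$. The Feynman--Kac formula and Gronwall's lemma give $\mathbb E_\nu\exp(N^d\int V_t)\le\exp(N^d\int\lambda)$. Any initial law has density at most $e^{CN^d}$ with respect to $\nu$, and we conclude by Markov's inequality. \fin

In particular, if $|\nu(Vw^2)|\le\delta(1+\cD)$ for all $w$, we may apply the lemma to $\pm c_0\delta^{-1}V1_{[0,t]}$. This gives
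\begin{equation}\label{small}
\mathbb P\Big(\Big|\int_0^tV(\eta(s))\,ds\Big|\ge C_T\delta\Big)\le2e^{-N^d}\qquad(t\le T).
\end{equation}

\pf{Proof of Theorem \ref{main}.} Let $D$ be given by Theorem \ref{fd}. For smooth $G$, put $\partial_i^NG=N(G(\cdot+e_i/N)-G)$. By (\ref{cur}),
\begin{equation}\label{mart}
\int G\,d(\varrho^N_t-\varrho^N_0)=\int_0^tY(\eta(s))\,ds+M_t,\qquad Y=N\Av_x\sum_i(\partial^N_iG)_x\,\tau_xW_i,
\end{equation}
where $M$ is a martingale with $\mathbb EM_T^2=O(N^{-d})$.

\emph{Tightness.} Apply Proposition \ref{static}(1) and Lemma \ref{FK} to $\pm(t-s)^{-1/2}Y1_{[s,t]}$. We get $|\int_s^tY|\le C_{G,T}\sqrt{t-s}$ outside an event of probability $2e^{-N^d}$. Take a union bound over $s,t\in N^{-2}\Z$ and use $|Y|\le C_GN$. With probability tending to one, the same bound then holds for all $s<t\le T$, up to $O(1/N)$. By Doob's inequality, the laws of $\varrho^N$ are tight in the Skorokhod space of measure valued paths. Every limit is concentrated on weakly continuous paths $\rho(t,x)\,dx$ with $0\le\rho\le1$ and $\rho(0,\cdot)=\rho_0$.

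\emph{Energy.} For smooth $G(t,x)$, apply the same two results to $V_t=N\Av_xG(t,x/N)\,\tau_x\nabla_i\eta_0$. After a summation by parts we find that, almost surely under any limit law,
\[
-\int_0^T\!\!\int\rho\,\partial_iG\le C\int_0^T\!\!\int G^2+C_1 .
\]
This holds simultaneously for a countable $C^1$-dense set of $G$. Hence $\nabla\rho\in L^2$.

\emph{The equation.} Fix $t$, a smooth $G$ on $\T^d$, and $\delta>0$. Take $u_i,h_{ij}$ from Theorem \ref{fd}, and write in (\ref{mart})
\[
W_i=\psi_i+Lu_i-\sum_j\nabla_jh_{ij},\qquad\sup_\rho[\psi_i]_\rho<\delta .
\]
By Proposition \ref{static}(2) and (\ref{small}), the $\psi_i$ contribute at most $C_{G,T}\delta$, with probability tending to one.

The $Lu_i$ contribute $\int_0^tN^2LX\,ds$, where $X=N^{-1}\Av_x\sum_i(\partial_i^NG)_x\tau_xu_i$. This tends to zero in probability, since $X=O(1/N)$ and the associated martingale has variance $O(N^{-d})$.

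After a summation by parts, the gradients contribute $\int_0^t\Av_x\sum_{i,j}(\partial_i\partial_jG)_x\tau_xh_{ij}\,ds+o(1)$. By Proposition \ref{static}(3) and (\ref{small}), we may replace $h_{ij}$ here by $A_{ij}(m_{\e N})$ for all small $\e$, again at a cost $C_{G,T}\delta$.

Let $N\to\infty$ along a convergent subsequence, then $\e\to0$, then $\delta\to0$. We obtain, almost surely,
\[
\int G\,(\rho(t,\cdot)-\rho_0)=\int_0^t\!\!\int\sum_{i,j}\partial_i\partial_jG\,A_{ij}(\rho)=-\int_0^t\!\!\int\nabla G\cdot D(\rho)\nabla\rho .
\]
By density and weak continuity, $\rho$ is a weak solution of (\ref{pde}). It is unique by Lemma \ref{uniq}. So the whole sequence converges to a deterministic continuous path, and the convergence is uniform in time, in probability. \fin

\section{Appendix}
The following lemma belongs to the $L^1$ theory of Chen and Perthame \cite{CP}. We give a direct proof along their lines. We set $D(0)=D(1)={\rm Id}$; this choice is immaterial, since $\nabla\rho=0$ almost everywhere on $\{\rho=0\}\cup\{\rho=1\}$.

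\begin{lem}\label{uniq} If $D$ is bounded, uniformly elliptic and continuous on $(0,1)$, then (\ref{pde}) has at most one weak solution.
\end{lem}
\textbf{Proof.} Let $\rho,\sigma$ be two solutions. They lie in $L^2(0,T;H^1)$, with time derivatives in $L^2(0,T;H^{-1})$. So they are continuous in $L^2$, and the chain rule in time is available.

Let $f\ge0$ be continuous on $[0,1]$, and let $\Psi''=f$ with $\Psi(0)=\Psi(1)=0$. Then $|\Psi|\le\int_0^1z(1-z)f(z)\,dz$. Testing the equation for $\sigma$ with $\Psi'(\sigma)$ gives
\begin{equation}\label{level}
\int_0^T\!\!\int f(\sigma)|\nabla\sigma|^2\le C\int_0^1z(1-z)f(z)\,dz .
\end{equation}
This is an inequality between measures, so it extends to all Borel $f\ge0$.

Let $\Theta_\delta(z)=(z^2+\delta^2)^{1/2}$. For $(s,y)\in[0,\e]^{d+1}$, let $\tilde\sigma(t,x)=\sigma(t+s,x+y)$, which solves the same equation. Test the difference of the equations for $\rho$ and $\tilde\sigma$ with $\Theta_\delta'(\rho-\tilde\sigma)$. By ellipticity and Young's inequality, for $t\le T-\e$,
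\[
\int\Theta_\delta(\rho-\tilde\sigma)\,dx\,\Big|_0^t\le C\int_0^t\!\!\int\Theta''_\delta(\rho-\tilde\sigma)\,|D(\rho)-D(\tilde\sigma)|^2|\nabla\tilde\sigma|^2 .
\]
Average over $(s,y)$, and apply (\ref{level}) with the value of $\rho$ held fixed. The right side becomes at most $C\e^{-d-1}\int_0^T\!\int K_\delta(\rho)$, where
\[
K_\delta(r)=\int_0^1\Theta''_\delta(r-z)\,|D(r)-D(z)|^2\,z(1-z)\,dz .
\]
As $\delta\to0$, the functions $K_\delta$ stay bounded and tend to zero at every $r\in[0,1]$. Hence the average of $\|\rho(t)-\tilde\sigma(t)\|_{L^1}$ is at most that of $\|\rho_0-\tilde\sigma(0)\|_{L^1}$. Letting $\e\to0$ gives $\rho=\sigma$. \fin

\end{document}
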